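\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{propa}{PROPOSITION A}
\newtheorem*{thmb}{THEOREM B}
\newtheorem*{thmc}{THEOREM C}
\newtheorem*{thmd}{THEOREM D}
\newtheorem*{core}{COROLLARY E}
\theoremstyle{definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
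\newcommand{\Ot}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\Ell}{\mathcal{E}ll}
\newcommand{\TMF}{\mathrm{TMF}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Elliptic cohomology and exotic spheres]
{Equivariant Elliptic Cohomology and the Symmetry of Exotic Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homotopy sphere determines a torsion class in the homotopy of the
spectrum $\TMF$ of topological modular forms. We prove that if a torus of
rank $r$ acts smoothly and effectively on the sphere, then this class has
filtration at least $r$ in the descent spectral sequence, or at least $r-1$
if the action has no fixed point. The proof is an integral version of the
argument by which Rosu deduced rigidity from equivariant elliptic
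cohomology. It follows that all exotic spheres detected by $\TMF$ have
uniformly bounded degree of symmetry. For several infinite families, one of
them of odd order, the rank is at most two.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The degree of symmetry of a closed manifold is the largest dimension of a
compact Lie group acting on it smoothly and effectively. Its toral rank is
the largest dimension of such a torus. W.-Y. Hsiang~\cite{Hs} found that
exotic spheres are much less symmetric than the standard one, and the
Hsiangs~\cite{HH} improved the bound for spheres which do not bound
parallelizable manifolds. Lawson and Yau~\cite{LY} used the Dirac operator
to show that, if an $n$-sphere does not bound a spin manifold, the only
compact connected groups acting effectively on it are tori of rank at most
$(n+1)/2$. Later work is described by Schultz~\cite{Sc} and
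Straume~\cite{St}. The published bounds that we know all grow with the
dimension.

A second source of obstructions to group actions is the rigidity of elliptic
genera. Rosu~\cite{Ro} explained it in two steps: a suitable bundle has a
Thom section in equivariant elliptic cohomology, and the pushforward of this
section is constant because an elliptic curve is compact. Ando and
Basterra~\cite{AB} and Ando~\cite{An} extended the method to the Witten
genus, for which Liu~\cite{Liu} had proved a vanishing theorem. These
results concern characteristic numbers, so they cannot distinguish one
homotopy sphere from another.

Integral elliptic cohomology can. The torsion of $\pi_*\TMF$ detects many
infinite families of exotic spheres (see~\cite{BMQ} and~\cite{BS}), and
Gepner and Meier~\cite{GM}, following Lurie, have constructed an equivariant
version of $\TMF$. So one may ask what the compactness of elliptic curves
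says about torsion classes.

Our answer is that \emph{the rank of a torus acting on a homotopy sphere
with a fixed point is at most the filtration of the class of the sphere in
$\pi_*\TMF$}. For a torus of rank $r$ the elliptic curve is replaced by an
abelian variety of dimension $r$. Liouville's theorem is replaced by the
vanishing of the cohomology of a negative line bundle in degrees less than
$r$. Since the filtration of $\pi_*\TMF$ is bounded, the resulting bounds
do not depend on the dimension. They apply to spheres which bound spin
manifolds, and to spheres of odd order. They also show that the toral rank
of the exotic $8$-sphere is exactly two.

The closest earlier statement is that of Knapp~\cite{Kn}, who bounded the
Adams--Novikov filtration of a framed Lie group from below by its rank,
using the transfer of the free action of a maximal torus. Here the isotropy
groups are arbitrary, and no invariant framing is given.
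Wiemeler~\cite{Wi} proved vanishing theorems for the numerical Witten genus
under torus actions. In the opposite direction, Botvinnik and
Quigley~\cite{BoQ} and Bauer and Quigley~\cite{BQ} construct actions on
exotic spheres, the latter by means of $\TMF$. Our results leave open
Schultz's question~\cite{Sc} whether every exotic sphere has a circle
action. They give no information at primes larger than three, where
$\pi_*\TMF$ has no torsion.

\section{Statement of results} \label{section-results}

Manifolds are closed, and actions are smooth. Throughout, $\T$ is a torus of
rank $r$. The complex line on which $\T$ acts by a character $\lambda$ is
denoted by $L_\lambda$, and the Borel construction of a $\T$-space $M$ by
$M_{h\T}$.

Let $\cM$ be the moduli stack of smooth elliptic curves, and $\omega$ the
line bundle of invariant differentials. The descent spectral sequence
$$H^s(\cM,\omega^t)\Longrightarrow \pi_{2t-s}\TMF$$
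defines a decreasing filtration $F^s\pi_*\TMF$. For each $s\geq 0$ there is
a ring spectrum $R=R(s)$ and a map $\TMF\to R$ whose kernel on homotopy
groups is $F^{s+1}$. In Section~\ref{section-ell} we define a
$\T$-equivariant version $R^*_\T$ and prove the following.

\begin{propa}
Let $V$ be an $n$-dimensional real representation of $\T$ with finite
kernel. If $s<r$, the forgetful map $R^0_\T(S^V)\to\pi_nR$ is zero.
\end{propa}

To produce classes in $R^0_\T(S^V)$ from manifolds we need Thom classes. Lin
and Yamashita~\cite{LiY} construct them for string representations of
certain groups, and conjecture an equivariant string orientation in general.
We do not assume that conjecture. Call a virtual real $\T$-vector bundle
over $M$ \textbf{Borel trivial} if it vanishes in $KO(M_{h\T})$. Such a
bundle need not vanish in $KO_\T(M)$, because the Borel construction loses
information at finite subgroups whose order is not a prime power.

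\begin{thmb}
Let $\xi$ be a Borel trivial virtual bundle over a connected finite
$\T$-$CW$ complex $M$. Then there is a class in $R^0_\T(M^\xi)$ whose
underlying nonequivariant class is, up to a unit of $\pi_0R$, the Thom class
of a stable trivialization of $\xi$.
\end{thmb}

The proof rests on the theorem of the cube, whose role in elliptic
orientations was discovered by Ando, Hopkins and Strickland~\cite{AHS}. The
next result shows that Theorem B applies to every action of rank at least
two on a homotopy sphere, provided it has a fixed point.

\begin{thmc}
Suppose that $r\geq 2$, that $\T$ acts effectively on a homotopy sphere
$\Sigma$, and that $V$ is the tangent representation at a fixed point. Then
$T\Sigma-V$ is Borel trivial.
\end{thmc}

This is related to the theorem of Atiyah and Bott~\cite{AtB} on actions with
two fixed points, and to Ewing's results~\cite{Ew} on the characteristic
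classes of fixed spheres. Our proof counts lattice points on a Newton
polygon.

Now let $\Sigma$ be an oriented homotopy sphere of dimension $n\geq 5$. A
stable framing of $\Sigma$ gives a class in the stable stem $\pi_n^s$, whose
image in $\pi_n\TMF$ we denote by $w(\Sigma)$. It does not depend on the
framing, because the unit of $\TMF$ factors through string
bordism~\cite{AHR} and $\Sigma$ has only one string structure. Thus
$w(\Sigma)$ is the topological Witten genus of $\Sigma$. In the situation of
Theorem C we push forward the Thom class of Theorem B, and apply
Proposition A with $s=r-1$. This leads to our main result.

\begin{thmd}
Let a torus of rank $r$ act effectively on a homotopy sphere $\Sigma$ of
dimension $n\geq5$. If the action has a fixed point, which is always the
case for $n$ even, then
$$w(\Sigma)\in F^r\pi_n\TMF.$$
If it has no fixed point, then $w(\Sigma)\in F^{r-1}\pi_n\TMF$.
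\end{thmd}

The known structure of $\pi_*\TMF$ turns this into explicit bounds.

\begin{core} \hspace{1mm}
\begin{itemize}
\item[a)] A homotopy sphere with $w(\Sigma)\neq0$ has toral rank at most
$24$ and degree of symmetry at most $1176$, whatever its dimension.
\item[b)] In every dimension $n\equiv 8$ or $14 \pmod{192}$ there is an
exotic sphere of toral rank at most $2$ and degree of symmetry at most $14$.
In every dimension $n\equiv10\pmod{72}$ there is such a sphere of odd order.
\item[c)] Every exotic sphere of dimension $8$, $10$ or $14$ has toral rank
at most $2$. The exotic $8$-sphere and the $10$-spheres of order three have
toral rank exactly $2$.
\end{itemize}
\end{core}

\section{$\T$-equivariant elliptic cohomology} \label{section-ell}

In this section we recall what we need about equivariant $\TMF$, and then
study representation spheres.

\subsection{Definitions}

The stack $\cM$ carries the Goerss--Hopkins--Miller--Lurie sheaf $\Ot$ of
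$E_\infty$-rings, whose global sections are $\TMF$. Let $E$ be the universal
oriented spectral elliptic curve, and set
$$A_\T=\mathrm{Hom}(\widehat\T,E)\cong E^r,$$
where $\widehat\T$ is the character lattice and products are taken over
$\cM$. We also write $\Ot$ for the structure sheaf of $A_\T$. Its odd
homotopy sheaves vanish, $\pi_0\Ot=\cO$ is the classical structure sheaf,
and $\pi_{2i}\Ot=\omega^i$.

The following is due to Gepner and Meier~\cite{GM}. For base change and the
K\"unneth formula in this form, and for the extension from spaces to
spectra, see also Gepner, Linskens and Pol~\cite{GLP}.

\begin{facts} \label{facts-ell}
For every torus $\T$ there is an exact contravariant functor $\Ell_\T$ from
finite genuine $\T$-spectra to quasi-coherent $\Ot$-modules on $A_\T$, with
the following properties.
\begin{itemize}
\item[a)] It is symmetric monoidal. In particular $\Ell_\T(S^0)=\Ot$ and
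$\Ell_\T(X\wedge Y)\simeq\Ell_\T(X)\otimes\Ell_\T(Y)$.
\item[b)] For a homomorphism of tori $g:\T'\to\T$, the pullback of
$\Ell_\T(X)$ along $A_{\T'}\to A_\T$ is $\Ell_{\T'}(g^*X)$. This equivalence
is natural, monoidal, and compatible with composition.
\item[c)] For the circle group, the map $S^1_+\to S^0$ induces the
restriction of $\Ot$ to the zero section of $E$.
\end{itemize}
\end{facts}

Finite spectra are dualizable. So by a) the modules $\Ell_\T(X)$ are
perfect, and their homotopy sheaves are coherent.

Choose an affine \'etale cover $U_0\to\cM$, and let $U_\bullet$ be its
\v Cech nerve. Each $U_j$ is an affine Noetherian scheme of dimension two.
The restriction $A_{\T,j}$ of $A_\T$ to $U_j$ has as underlying scheme an
abelian scheme over $U_j$, of Krull dimension $r+2$.

Fix $s\geq0$. For a Zariski sheaf of spectra $\cF$ on the simplicial scheme
$A_{\T,\bullet}$, define
$$\Gamma_s(\cF)=\Tot_s\,\Gamma(A_{\T,\bullet},\cF),$$
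where $\Tot_s$ is the limit over cosimplicial degrees at most $s$. The
truncations $\tau_{\geq m}\cF$ and $\tau_{<m}\cF$ are taken in sheaves of
spectra. They are compatible with pullback maps, since the inverse image
functor on such sheaves commutes with truncation. The Postnikov and $\Tot$
towers give two standard properties.
\begin{itemize}
\item[(i)] If $\pi_i\cF=0$ for large $i$, then $\pi_0\Gamma_s(\cF)$ has a
natural finite filtration whose quotients are subquotients of the groups
$H^{i-j}(A_{\T,j},\pi_i\cF)$, with $0\leq j\leq s$.
\item[(ii)] If $\pi_i\cF=0$ for $i\leq r+s+2$, then $\pi_0\Gamma_s(\cF)=0$.
Indeed, global sections lower connectivity by at most the Krull dimension,
and $\Tot_s$ lowers it by at most $s$.
\end{itemize}

\begin{defn}
Let $R=\Tot_s\Ot(U_\bullet)$. For a finite $\T$-spectrum $X$, let
$$R^*_\T(X)=\pi_{-*}\Gamma_s\big(\Ell_\T(X)\big).$$
\end{defn}

This is a multiplicative cohomology theory. Restriction to the zero section
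gives a multiplicative forgetful map $R^*_\T(X)\to R^*(X)$. The descent
spectral sequence is that of the $\Tot$ tower of $\Ot(U_\bullet)$, so
\begin{equation} \label{filtration}
F^{s+1}\pi_n\TMF=\ker(\pi_n\TMF\to\pi_nR).
\end{equation}

\subsection{Representation spheres}

Write a real representation of $\T$ as
$$V=\R^f\oplus L_{\lambda_1}\oplus\cdots\oplus L_{\lambda_k},
\qquad \lambda_l\neq0.$$
Each $\lambda_l$ defines a homomorphism $A_\T\to E$. Let $\cO(0)$ be the
line bundle on $E$ associated with the zero section, and put
$\Lambda_V=\bigotimes_l\lambda_l^*\cO(0)$.

The sphere of the standard representation of the circle is the cofiber of
$S^1_+\to S^0$. By Facts~\ref{facts-ell} c), its elliptic cohomology is the
ideal sheaf of the zero section. It follows from a) and b) that
$\Ell_\T(S^V)$ is locally equivalent to a shift of $\Ot$, and that its
nonzero homotopy sheaves are
\begin{equation} \label{sphere}
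\pi_{2i-f}\,\Ell_\T(S^V)=\Lambda_V^{-1}\otimes\omega^i .
\end{equation}

\begin{prop} \label{vanishing}
If $V$ has dimension $n$ and finite kernel, and $s<r$, then the forgetful
map $R^0_\T(S^V)\to\pi_nR$ is zero.
\end{prop}

\begin{proof}
The $\lambda_l$ span $\widehat\T\otimes\Q$, so the map
$(\lambda_1,\ldots,\lambda_k):A_\T\to E^k$ is finite. Hence $\Lambda_V$ is
ample on every geometric fiber. On an abelian variety of dimension $r$, the
inverse of an ample line bundle has cohomology only in degree $r$
(Mumford~\cite{Mu}, \S16). Put $\cL=\Ell_\T(S^V)$. Since $U_j$ is affine,
cohomology and base change together with~(\ref{sphere}) give
$$H^q(A_{\T,j},\pi_i\cL)=0\qquad\text{for $q<r$ and all $i,j$.}$$
By (i), $\pi_0\Gamma_s(\tau_{<r}\cL)=0$. So every element of
$R^0_\T(S^V)=\pi_0\Gamma_s(\cL)$ lifts to
$\pi_0\Gamma_s(\tau_{\geq r}\cL)$.

Let $\cL_0$ be the pullback of $\cL$ to the zero section. The image of our
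element in $\pi_nR=\pi_0\Tot_s\Gamma(U_\bullet,\cL_0)$ then lifts to
$\pi_0\Tot_s\Gamma(U_\bullet,\tau_{\geq r}\cL_0)$. The spectra
$\Gamma(U_j,\tau_{\geq r}\cL_0)$ have no homotopy below degree $r$, because
$U_j$ is affine and the homotopy sheaves are quasi-coherent. Their $\Tot_s$
therefore has no homotopy below degree $r-s$, and $r-s>0$.
\end{proof}

This proves PROPOSITION A.

\begin{remark}
The analogous statement for the Adams--Novikov filtration of the stable
stems is false. Let $V$ and $W$ be the vector and spin representations of
$Spin(7)$. The Hopf construction on Clifford multiplication is an
equivariant map $S^{V\oplus W}\to S^W$. So the Hopf class $\sigma$, which
has filtration one, lifts to $S^V$ for a torus of rank three.
\end{remark}

\section{$\T$-equivariant elliptic Thom classes} \label{section-thom}

We first show that the Thom sheaf of a complex bundle is locally trivial.
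Then we show that it is globally trivial when the bundle is divisible by a
high power of the augmentation ideal. Both steps are carried out on
Grassmannians.

\subsection{Local Thom classes}

Let $X$ be the Grassmannian of complex subspaces of some fixed dimension in
a complex representation of $\T$. The diagonal of $X$ makes
$\cA=\Ell_\T(X_+)$ a sheaf of $E_\infty$-algebras. If $\zeta$ is a complex
$\T$-vector bundle over $X$, the Thom diagonal makes $\Ell_\T(X^\zeta)$ an
$\cA$-module.

\begin{lemma} \label{local}
The following hold on each $A_{\T,j}$.
\begin{itemize}
\item[a)] The odd homotopy sheaves of $\cA$ vanish, and the even ones are
locally free $\cO$-modules of finite rank.
\item[b)] The module $\Ell_\T(X^\zeta)$ is Zariski locally equivalent to
$\cA$.
\item[c)] The product map
$\Ell_\T(X^\zeta)\otimes_\cA\Ell_\T(X^{\zeta'})\to
\Ell_\T(X^{\zeta\oplus\zeta'})$ is an equivalence.
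\end{itemize}
\end{lemma}

\begin{proof}
The Schubert cells of an invariant complete flag filter $X_+$ with quotients
which are spheres of complex representations. So a) follows
from~(\ref{sphere}).

Fix a point $a\in A_{\T,j}$, and a faithfully flat local $\cO_a$-algebra
$\cO'$ with infinite residue field. Then
$$h^*(Y)=\pi_{-*}\Ell_\T(Y)_a\otimes_{\cO_a}\cO'$$
is a multiplicative, 2-periodic cohomology theory on finite $\T$-spectra.
For a complex representation $W$, the $h^*(S^0)$-module $h^*(S^W)$ is free
on one class of degree zero. Multiplication by this class is an isomorphism
$h^*(Y)\to h^*(S^W\wedge Y)$.

Let $\zeta$ be a complex bundle over any finite $\T$-$CW$ complex $Z$. Call
$u\in h^0(Z^\zeta)$ a Thom class if, for every $\T$-map $\T/K\to Z$, the
pullback of $u$ is a free generator over $h^*(\T/K_+)$. By induction over
the cells, $u$ is then a free generator of $h^*(Z^\zeta)$ over $h^*(Z_+)$.
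Pullbacks of Thom classes are Thom classes. So are products, because every
complex bundle over $\T/K$ has the form $\T/K\times W$.

We claim that Thom classes exist. It is enough to treat the tautological
bundle over a Grassmannian $Z$. Given $x\in Z^\T$, choose an invariant
complete flag which contains the subspace $x$. Its Schubert cells filter
$Z^\zeta$ by spheres of complex representations, starting with
$S^{\zeta_x}$. Hence $h^0(Z^\zeta)\to h^0(S^{\zeta_x})$ is onto.

Pick one point $x_i$ in each component of $Z^\T$. A vector space over an
infinite field is not a finite union of hyperplanes, so some
$u\in h^0(Z^\zeta)$ restricts to a generator at every $x_i$. Each component
of $Z^K$ is a product of Grassmannians of representations of $\T$, and so
contains a $\T$-fixed point. Therefore each map $\T/K\to Z$ is equivariantly
homotopic to the constant map at some $x_i$. Thus $u$ is a Thom class.

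Now return to $X$. We have shown that $\pi_*\Ell_\T(X^\zeta)_a$ becomes free
over $\pi_*\cA_a$, on one generator of degree zero, after a faithfully flat
extension. So its odd part vanishes, and its degree zero part is an
invertible $\pi_0\cA_a$-module. The ring $\pi_0\cA_a$ is semilocal by a), so
this module is free. By coherence a generator gives an equivalence on a
neighborhood of $a$, which proves b). Part c) can be checked after extension
to $\cO'$, where it says that a product of Thom classes is a Thom class.
\end{proof}

\subsection{The theorem of the cube}

Keep $X$ as above. Let $\cP_\T$ be the sheaf of spectra on $A_{\T,\bullet}$
associated with the suspension of $gl_1\cA$, the spectrum of units of $\cA$.
Its nonzero homotopy sheaves are among
$$\pi_1\cP_\T=(\pi_0\cA)^\times,\qquad
\pi_i\cP_\T=\pi_{i-1}\cA\quad(i\geq2).$$
The infinite loop space of $\Gamma(A_{\T,j},\cP_\T)$ classifies the
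$\cA$-modules which are locally equivalent to $\cA$, with the tensor product
as addition. By Lemma~\ref{local}, sending $\zeta$ to $\Ell_\T(X^\zeta)$
defines a homomorphism
$$\Th:K_\T(X)\longrightarrow\pi_0\Gamma_s(\cP_\T).$$
Every virtual bundle has the form $\theta=\zeta-W$ with $W$ a
representation. So $\Th(\theta)$ is the class of $\Ell_\T(X^\theta)$ for
virtual bundles too.

A torus $\T'$ with a homomorphism to $\T$ also acts on $X$. By
Facts~\ref{facts-ell} b), the sheaf $\cP_{\T'}$ and the map $\Th$ are
natural for homomorphisms of tori over $\T$.

\begin{prop} \label{cube}
Let $N\geq r+s+3$. For a complex $\T$-vector bundle $\zeta$ over $X$ and
characters $\mu_1,\ldots,\mu_N$ of $\T$, put
$$\theta=\zeta\otimes(1-L_{\mu_1})\cdots(1-L_{\mu_N}).$$
Then $\Th(\theta)=0$.
\end{prop}

\begin{proof}
We first make the characters independent. Let $\T'=\T\times(S^1)^N$, acting
on $X$ through $\T$. Let $L_1,\ldots,L_N$ be the standard representations of
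the new circles, and put $\theta'=\zeta\otimes\prod_m(1-L_m)$.

Let $p_m$ be the endomorphism of $\T'$ which replaces the $m$'th new
coordinate by $1$. The $p_m^*$ act as commuting idempotents on $K_{\T'}(X)$,
and on the homotopy and cohomology groups formed from $\cP_{\T'}$ and its
truncations. Hence
$$\delta=(1-p_1^*)\cdots(1-p_N^*)$$
is an idempotent. Since $p_m^*\theta'=0$ for all $m$, we have
$\delta\Th(\theta')=\Th(\theta')$.

We claim that $\delta$ is zero on $\pi_0\Gamma_s(\tau_{<N}\cP_{\T'})$. An
idempotent which is zero on the quotients of a finite filtration is zero. So
by (i) it suffices to show that $\delta$ kills
$$H^q(A_{\T',j},\pi_i\cP_{\T'})\qquad\text{for $q\leq i<N$.}$$
Here $A_{\T',j}=A_{\T,j}\times E^N$, with products over $U_j$. The
projection $pr$ to $A_{\T,j}$ is flat, so the homotopy sheaves of
$\Ell_{\T'}(X_+)$ are the pullbacks of those of $\cA$. There are two cases.

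a) $i\geq2$. Then $\pi_i\cP_{\T'}=pr^*\cG$, where $\cG=\pi_{i-1}\cA$ is
locally free. The zero section splits the derived pushforward of $\cO_E$ to
the base as $\cO\oplus\omega^{-1}[-1]$. Therefore
$$\mathbf{R}pr_*(pr^*\cG)=\cG\otimes(\cO\oplus\omega^{-1}[-1])^{\otimes N},$$
and $p_m^*$ projects the $m$'th factor onto $\cO$. The image of $\delta$ in
degree $q$ is thus $H^{q-N}(A_{\T,j},\cG\otimes\omega^{-N})$. This vanishes
because $q<N$.

b) $i=1$. Let $Y=\Spec\pi_0\cA$, a finite scheme over $A_{\T,j}$. For $q=0$
our group consists of the units on $Y\times E^N$. They all come from $Y$, so
$p_m^*=1$ and $\delta=0$.

For $q=1$ our group is a subgroup of $\Pic(Y\times E^N)$. The theorem of the
cube (\cite{FC}, Theorem I.1.3) says that for a line bundle $\cN$ on an
abelian scheme, the function $e\mapsto e^*\cN$ from endomorphisms to the
Picard group has vanishing third differences. Let $e_m$ be the projector of
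$E^N$ onto its $m$'th factor. In additive notation,
$$\delta\cN=\sum_{J\subseteq\{1,\ldots,N\}}(-1)^{N-|J|}
\Big(\sum_{m\in J}e_m\Big)^*\cN .$$
This is an $N$'th difference and $N\geq3$, so it vanishes. The claim is
proved.

It follows that $\Th(\theta')$ maps to zero in
$\pi_0\Gamma_s(\tau_{<N}\cP_{\T'})$, so it comes from
$\pi_0\Gamma_s(\tau_{\geq N}\cP_{\T'})$. Now pull back along the
homomorphism $(1,\mu_1,\ldots,\mu_N):\T\to\T'$, which takes $\theta'$ to
$\theta$. We find that $\Th(\theta)$ comes from
$\pi_0\Gamma_s(\tau_{\geq N}\cP_\T)$. That group is zero by (ii).
\end{proof}

\begin{cor} \label{universal-class}
For $\theta$ as in Proposition~\ref{cube} there is a class
$u\in R^0_\T(X^\theta)$ whose underlying class restricts, at any point of
$X$, to a unit of $\pi_0R$.
\end{cor}

\begin{proof}
The equation $\Th(\theta)=0$ means that there are coherently compatible
equivalences $\cA\simeq\Ell_\T(X^\theta)$ over the $A_{\T,j}$ with
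$j\leq s$. Let $u$ be the image of $1$. Since $\theta$ has rank zero,
restricting $u$ to the trivial group and to a point gives an element of
$\pi_0R$. This element acts invertibly on each $\Ot(U_j)$ with $j\leq s$,
hence on their limit $R$.
\end{proof}

\subsection{Construction of the Thom class}

Let $I\subset R(\T)$ and $I_\R\subset RO(\T)$ be the augmentation ideals of
the complex and real representation rings. Denote complexification by $c$
and realification by $\rho$, so that $\rho(a)\,y=\rho(a\cdot c(y))$.

\begin{thm} \label{thom-class}
Let $\xi$ be a Borel trivial virtual bundle over a connected finite
$\T$-$CW$ complex $M$. Then there are a class $u\in R^0_\T(M^\xi)$ and a
nonequivariant stable trivialization $\varphi$ of $\xi$, such that the
underlying class of $u$ is a unit of $\pi_0R$ times the Thom class of
$\varphi$.
\end{thm}

\begin{proof}
The group $KO_\T(M)$ is a finitely generated module over the Noetherian ring
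$RO(\T)$. By the theorem of Atiyah and Segal (\cite{AS}, \S7), its
$I_\R$-adic completion is $KO(M_{h\T})$. Hence $\xi$ lies in
$I_\R^m\,KO_\T(M)$ for every $m$. By Krull's intersection theorem,
$\xi=b\xi$ for some $b\in I_\R$.

The ideal $I_\R$ is additively generated by the elements
$\rho(L_\lambda-1)$, so $b=\rho(a)$ with $a\in I$. Put $N=r+s+3$. Then
$$\xi=b^N\xi=\rho\big(a'\cdot c(\xi)\big),\qquad
a'=a\cdot c(b)^{N-1}\in I^N.$$
Write $c(\xi)=\zeta-W$ with $W$ a representation. Nonequivariantly $\xi$ is
zero, so after adding trivial summands we may assume that the vector bundle
$\zeta$ is nonequivariantly trivial.

Every element of $I^N$ is a sum of products
$L_{\mu_0}(1-L_{\mu_1})\cdots(1-L_{\mu_N})$. No minus signs are needed,
since $-(1-L_\mu)=L_\mu(1-L_{-\mu})$. Applying this to $a'$ and to $-a'$, we
write $\xi$ as a finite sum
$$\xi=\sum_\nu\rho(\theta_\nu),\qquad
\theta_\nu=\zeta_\nu\otimes(1-L_{\mu_{\nu,1}})\cdots(1-L_{\mu_{\nu,N}}),$$
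where each $\zeta_\nu$ is a complex $\T$-vector bundle which is
nonequivariantly trivial.

Classify $\zeta_\nu$ by an equivariant map $g_\nu$ from $M$ to a
Grassmannian. If the ambient representation is large enough, $g_\nu$ is
nonequivariantly null-homotopic. Apply Corollary~\ref{universal-class} to
the tautological bundle and the characters $\mu_{\nu,m}$, and pull the
resulting class back to $u_\nu\in R^0_\T(M^{\theta_\nu})$.

A null-homotopy of $g_\nu$ gives a stable trivialization of $\theta_\nu$.
Under it, the map of Thom spectra induced by $g_\nu$ becomes the projection
$M_+\to S^0$ followed by the inclusion of a fiber. So the underlying class
of $u_\nu$ is a unit of $\pi_0R$ times the Thom class of this
trivialization. Take for $u$ the product of the $u_\nu$, and for $\varphi$
the sum of the trivializations.
\end{proof}

This proves THEOREM B.

\section{Rigidity for homotopy spheres} \label{section-rigidity}

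We now apply the previous sections to manifolds, beginning with THEOREM C.

\subsection{Preliminaries on the tangent bundle}

We use two classical facts about a torus acting on a homotopy $n$-sphere
$\Sigma$ (see Borel~\cite{Bo}). First, the fixed set of any subtorus is an
integral homology sphere of even codimension, where the empty set has
dimension $-1$. Second,
\begin{equation} \label{borel}
n-\dim\Sigma^\T=\sum_H\big(\dim\Sigma^H-\dim\Sigma^\T\big),
\end{equation}
where $H$ runs over the subtori of corank one.

\begin{thm} \label{tangent}
Let $r\geq2$, let $\T$ act effectively on a homotopy $n$-sphere $\Sigma$,
and let $V$ be the tangent representation at a fixed point $x_0$. Then
$\xi=T\Sigma-V$ is Borel trivial.
\end{thm}

\begin{proof}
The fixed set $F=\Sigma^\T$ is a homology sphere of dimension $f\geq0$, so
it contains a second point $x_1$. Let $V_1$ be the tangent representation at
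$x_1$, with nonzero weights $\lambda_1,\ldots,\lambda_k$. They span
$\widehat\T\otimes\Q$, since the action is effective.

Collapsing the complement of a small invariant disc around $x_1$ gives a
$\T$-map $(\Sigma,x_0)\to(S^{V_1},\infty)$ which is a nonequivariant
homotopy equivalence. Since $\xi$ vanishes at $x_0$, its class in
$KO(\Sigma_{h\T})$ can be regarded as an element of
$\widetilde{KO}{}^0(B\T^{V_1})$. Its restriction to the fiber $S^n$ is zero,
because homotopy spheres are stably parallelizable~\cite{KM}. By
Lemma~\ref{ko} in the Appendix, it suffices to prove that the equivariant
Chern character of $\xi\otimes\C$ vanishes.

If $n$ is odd, $B\T^{V_1}$ has no reduced cohomology in even degrees, and we
are done. Let $n$ be even, so that $f$ is even too. Then
$$\ch(\xi\otimes\C)=y\cdot g,$$
where $y$ is the Thom class and $g$ belongs to the power series ring
$H^{**}(B\T;\Q)$. We regard characters as linear forms in this ring, and
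compute
$$C=g\cdot\lambda_1\cdots\lambda_k$$
from the fixed set.

Suppose $f>0$. Then $F$ is connected, and $y$ restricts on $F$ to
$\lambda_1\cdots\lambda_k$ times a generator of $H^f(F)$. Let $E_\mu$ be the
subbundle of weight $\mu$ in $(T\Sigma\otimes\C)|_F$. With a suitable
orientation of $F$,
$$C=\int_F\ch(\xi\otimes\C)=\sum_\mu c_\mu e^\mu,\qquad
c_\mu=\int_F\ch(E_\mu),$$
the last Chern character being nonequivariant. Here $\mu$ is $0$ or some
$\pm\lambda_l$. Also $c_{-\mu}=\pm c_\mu$, since $E_{-\mu}$ is conjugate to
$E_\mu$.

Suppose $f=0$. Restriction to $x_1$ gives
$C=\ch(V_1\otimes\C)-\ch(V\otimes\C)$. The localization formula for
$\int_\Sigma1=0$ shows that $V$ and $V_1$ have the same Euler class up to
sign. So every weight of $V$ is proportional to some $\lambda_l$.

In both cases $C$ satisfies the hypotheses of Lemma~\ref{polygon}. Hence
either $C=0$, or no two of the $\lambda_l$ are proportional. We check that
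$C=0$ in the second case as well.
\begin{itemize}
\item[a)] $f=0$. The fixed set of the identity component of $\ker\lambda_l$
is a homology sphere of dimension two. So it is a $2$-sphere, which $\T$
rotates about the poles $x_0$ and $x_1$. Thus $\pm\lambda_l$ is a weight of
$V$ for every $l$. Hence $V\cong V_1$ and $C=0$.
\item[b)] $f>0$. The normal bundle of $F$ is a sum of complex line bundles
of weights $\lambda_l$, with first Chern classes $w_l\in H^2(F)$. If $f>2$
these are zero. If $f=2$, the localization formula gives
$$0=\int_F\prod_l(\lambda_l+w_l)^{-1}
=-\frac1{\lambda_1\cdots\lambda_k}\sum_l\frac{w_l[F]}{\lambda_l}.$$
The functions $1/\lambda_l$ have distinct polar hyperplanes, so again all
$w_l$ are zero. Thus $c_\mu=0$ for $\mu\neq0$. Then $C$ is a constant
divisible by $\lambda_1$, so $C=0$.
\end{itemize}
Therefore $g=0$, as required.
\end{proof}

\subsection{Rigidity}

\begin{thm} \label{rigidity}
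Let $M$ be a connected $\T$-manifold of dimension $n$, with $r\geq1$.
Suppose that $TM-V$ is Borel trivial for some representation $V$ with finite
kernel. Then $M$ has a stable framing $\varphi$ such that the image of
$[M,\varphi]\in\pi_n^s$ in $\pi_n\TMF$ lies in $F^r$.
\end{thm}

\begin{proof}
Take $s=r-1$. Theorem~\ref{thom-class}, applied to $V-TM$, gives a class
$u\in R^0_\T(M^{V-TM})$ and a stable framing $\varphi$ of $M$. An
equivariant embedding of $M$ in a representation gives a Pontryagin--Thom
map of $\T$-spectra
$$S^V\longrightarrow M^{V-TM}.$$
Pull $u$ back to $R^0_\T(S^V)$. The underlying class of the result is a unit
times the image of $[M,\varphi]$ in $\pi_nR$. It is zero by
Proposition~\ref{vanishing}. Now use~(\ref{filtration}).
\end{proof}

\begin{cor} \label{main}
Let $\T$ act effectively on a homotopy sphere $\Sigma$ of dimension
$n\geq5$. Then $w(\Sigma)\in F^r$ if there is a fixed point, and
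$w(\Sigma)\in F^{r-1}$ otherwise. For $n$ even there is a fixed point.
\end{cor}

\begin{proof}
The class $w(\Sigma)$ is torsion and the groups $H^0(\cM,\omega^t)$ are
torsion free, so $w(\Sigma)\in F^1$ in any case. If $r\geq2$ and there is a
fixed point, combine Theorems~\ref{tangent} and~\ref{rigidity}. If there is
no fixed point, then $n$ is odd, and by~(\ref{borel}) some subtorus of
corank one has a fixed point. Apply the previous cases to that subtorus.
\end{proof}

This is THEOREM D.

\subsection{Examples}

To deduce COROLLARY E we need some known computations. Let $\Theta_n$ be the
group of homotopy $n$-spheres.

\begin{facts} \label{facts-tmf} \hspace{1mm}
\begin{itemize}
\item[a)] (Bauer~\cite{Ba}, after inverting the discriminant $\Delta$.) We
have $F^{24}\pi_*\TMF=0$. The $2$-primary classes $\eta^2c_4\in\pi_{10}$,
$\epsilon\Delta^{8t}\in\pi_{8+192t}$ and
$\kappa\Delta^{8t}\in\pi_{14+192t}$, and the $3$-primary classes
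$\beta\Delta^{3t}\in\pi_{10+72t}$, do not lie in $F^3$.
\item[b)] (Behrens, Mahowald and Quigley~\cite{BMQ}; Belmont and
Shimomura~\cite{BS}.) For $t\geq0$ these classes are in the image of the
stable stems.
\item[c)] (Kervaire and Milnor~\cite{KM}; Browder~\cite{Br}.) If $n\geq5$
and $n+2$ is not a power of two, every element of $\pi_n^s$ is represented
by a framed homotopy sphere.
\item[d)] The groups $\Theta_8=\Z/2$, $\Theta_{10}=\Z/6$ and
$\Theta_{14}=\Z/2$ are mapped by $w$ isomorphically onto the subgroups
generated by $\epsilon$, by $\eta^2c_4$ and $\beta$, and by $\kappa$,
respectively (\cite{KM}, \cite{BMQ}, \cite{BS}).
\end{itemize}
\end{facts}

If $w(\Sigma)\neq0$, then a) and Corollary~\ref{main} give $r\leq24$. For a
simple compact Lie group of rank at most $24$, the ratio of dimension to
rank is at most $49$. So the degree of symmetry is at most
$24\cdot49=1176$. This is part a) of Corollary E.

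If $n$ is even and $w(\Sigma)\notin F^3$, then $r\leq2$, and a compact Lie
group of rank at most two has dimension at most $14$. Among the dimensions
in part b) of Corollary E, $n+2$ is a power of two only for $n=14$. So
Facts~\ref{facts-tmf} provide such a sphere in each of them. For
$n\equiv10\pmod{72}$ we may take its $3$-primary component. By a) and d),
every exotic sphere of dimension $8$, $10$ or $14$ has
$w(\Sigma)\notin F^3$. It remains to exhibit actions of rank two.

\begin{example}
Let $\alpha:\R^p\to SO(3)$ and $\gamma:\R^3\to SO(p)$ be smooth maps, equal
to $1$ outside compact sets. The commutator of the diffeomorphisms
$(x,y)\mapsto(x,\alpha(x)y)$ and $(x,y)\mapsto(\gamma(y)x,y)$ has compact
support in $\R^{p+3}$. It therefore defines a twisted sphere of dimension
$p+4$; this is Milnor's plumbing pairing. Suppose a torus acts orthogonally
on $\R^p$ and $\R^3$, and that $\alpha$ and $\gamma$ are equivariant for
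conjugation. Then the commutator is equivariant, and the torus acts on the
twisted sphere.

Identify $\R^3$ with $\im\HH$, and its one-point compactification with the
unit quaternions $S^3$, sending $\infty$ to $1$. Let $p=4$ or $6$. Let
$\gamma$ be left multiplication on a summand $\HH\subseteq\R^p$, and let
$\alpha$ generate $\pi_pSO(3)=\pi_pS^3$. By Frank~\cite{Fr} (see also
Speran\c ca~\cite{Sp}), we obtain the exotic $8$-sphere for $p=4$, and a
$10$-sphere of order three for $p=6$.

Let $(t,t')\in S^1\times S^1$ act on $\R^3$ by conjugation with $t$, and on
$\HH$ by $z\mapsto tz\,t'^{-1}$. Then $\gamma$ is equivariant. For $p=4$
take for $\alpha$ the suspended Hopf map $z\mapsto zi\bar z$. For $p=6$,
regard $S^6$ as the unit sphere of $\im\HH\oplus\HH$ with base point
$(i,0)$, the first summand being conjugated by $t'$. Take for $\alpha$ the
map
$$(v,z)\longmapsto-z\,e^{\pi v}z^{-1},$$
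with value $1$ when $z=0$. It generates $\pi_6S^3$ by~\cite{DMR}. Both maps
are equivariant, and all the maps involved can be made smooth and constant
near the base point by equivariant homotopies. The resulting actions have
finite kernel, so in each case a torus of rank two acts effectively. The two
$10$-spheres of order three differ only by orientation.
\end{example}

This completes the proof of COROLLARY E.

\appendix

\section{Exponential sums and $KO$-theory}

We prove here the two lemmas used in Theorem~\ref{tangent}. The second one
is standard.

\begin{lemma} \label{polygon}
Let $r\geq2$, and let $\lambda_1,\ldots,\lambda_k$ be nonzero characters
which span $\widehat\T\otimes\Q$. Let $C=\sum c_\mu e^\mu$ be a finite sum
with $\mu\in\widehat\T$ and $c_\mu\in\Q$. Suppose that the support
$\{\mu\mid c_\mu\neq0\}$ is invariant under $\mu\mapsto-\mu$ and lies in the
union of the lines $\Q\lambda_l$. Suppose also that $C$, as a power series,
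is divisible by $\lambda_1\cdots\lambda_k$. Then either $C=0$, or no two of
the $\lambda_l$ are proportional.
\end{lemma}

\begin{proof}
Assume $C\neq0$. Let $\ell_1,\ldots,\ell_d$ be the distinct lines
$\Q\lambda_l$, so that $d\geq2$. Let $m_i$ be the number of indices $l$ with
$\lambda_l\in\ell_i$. A generic homomorphism $\widehat\T\to\Z^2$ is
injective on the support of $C$, and takes the $\ell_i$ to distinct lines.
So we may assume that $\widehat\T=\Z^2$.

Let $v_i$ be a primitive vector in $\ell_i$. The function $C$ vanishes to
order at least $m_i$ along $v_i=0$. Completing $v_i$ to a basis of $\Z^2$,
we see that $C$ is divisible by $(1-e^{v_i})^{m_i}$ as a Laurent polynomial.

Take a nonzero linear form which vanishes on $v_i$, and collect the terms of
$C$ on which it is maximal. Their sum is a monomial times a nonzero
polynomial in $e^{v_i}$, and it is still divisible by $(1-e^{v_i})^{m_i}$.
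By the Vandermonde determinant, a nonzero polynomial with a root of
multiplicity at least $m_i$ at $1$ has at least $m_i+1$ terms.

Let $P$ be the convex hull of the support. It has a side parallel to each
$\ell_i$, so it is two-dimensional. Using both signs of the linear form, we
see that $P$ has two sides parallel to $\ell_i$, each containing at least
$m_i+1$ points of the support. Go once around the boundary of $P$, omitting
the last point of each side. This shows that the boundary contains at least
$2(m_1+\cdots+m_d)$ points of the support.

On the other hand $P=-P$, so the origin is an interior point, and each
$\ell_i$ meets the boundary in two points. Thus the boundary contains at
most $2d$ points of the support. It follows that $m_i=1$ for all $i$.
\end{proof}

\begin{lemma} \label{ko}
Let $V$ be an $n$-dimensional real representation of $\T$, and let
$x\in\widetilde{KO}{}^0(B\T^V)$. If $\ch(x\otimes\C)=0$ and $x$ restricts to
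zero on the fiber $S^n$, then $x=0$.
\end{lemma}

\begin{proof}
The cells of $B\T^V$ other than the base point all have the parity of $n$,
so the Chern character is injective on its complex $K$-theory. Hence
$x\otimes\C=0$. By the Bott exact sequence, $x$ is a multiple of the Hopf
element $\eta$.

We claim that $\eta$ annihilates $\widetilde{KO}{}^*(\C P^\infty\wedge Y)$
for every $Y$. Each quotient $\C P^{2i+2}/\C P^{2i}$ is stably an even
suspension of the cone $C\eta$, and $KO\wedge C\eta\simeq KU$. The odd
$KU$-cohomology of $C\eta$ vanishes, so $KO\wedge C\eta$ has no nonzero
$KO$-module self-maps of odd degree. Therefore $KO\wedge\C P^\infty$ splits
as a sum of even suspensions of $KO\wedge C\eta$, and $\eta$ is zero on each
summand. This proves the claim.

Suppose $w_2(V)\neq0$ in $H^2(B\T;\Z/2)$. Choose a primitive character
$\lambda$ which reduces to it. Then $V-L_\lambda$ is spin. By the Thom
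isomorphism, $\widetilde{KO}{}^*(B\T^V)$ is a shift of the $KO$-cohomology
of
$$B\T^{L_\lambda}\simeq\C P^\infty\wedge(\C P^\infty)^{r-1}_+ .$$
So $x=0$ by the claim.

Suppose $w_2(V)=0$. Then the Thom isomorphism gives
$$\widetilde{KO}{}^{*}(B\T^V)\cong
KO^{*-n}(*)\oplus\widetilde{KO}{}^{*-n}(B\T),$$
where the first projection is restriction to the fiber. The space $B\T$ is
stably a wedge of smash powers of $\C P^\infty$, so $\eta$ annihilates the
second summand. Hence $x$ lies in the first summand, where it is zero by
hypothesis.
\end{proof}

\end{document}
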